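\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qa}{\mathbb{Q}^{alg}}
\newcommand{\hh}{\hat{h}}
\newcommand{\rk}{\mathrm{rank}\,}

\begin{document}

\title[Arithmetic progressions on elliptic curves]{An elementary proof that long arithmetic progressions on elliptic curves force large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Garcia-Fritz and Pasten proved that an arithmetic progression among the values of a rational function on a finite rank subgroup of an elliptic curve has length at most exponential in the rank. We give a short proof of their theorem, in full generality and with explicit constants. It uses Cramer's rule, the canonical height and a packing argument, and needs neither Nevanlinna theory nor any case of the Mordell--Lang conjecture. A supplementary argument with local heights makes the bound independent of the curve.
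\end{abstract}

\maketitle

\section{Introduction}

Little is known about what makes the rank of an elliptic curve over $\Q$ large. Bremner \cite{Bremner} observed that rational points whose $x$-coordinates are in arithmetic progression tend to be independent, and this led him to conjecture that long progressions occur only on curves of large rank.

For an elliptic curve $E$ over $\Q$ with equation $y^2=x^3+a_2x^2+a_4x+a_6$, write $\beta_x(E)$ for the greatest length of a non-trivial (that is, non-constant) arithmetic progression formed by $x$-coordinates of rational points, or $1$ if there is none. Define $\beta_y(E)$ in the same way with $y$-coordinates. Garcia-Fritz and Pasten \cite{GFP} proved Bremner's conjecture for curves of fixed $j$-invariant, together with an analogue for torsion points. Apart from the values of the constants, the next two statements are their Theorems 1.1 and 1.2. Here $h$ is the logarithmic Weil height.

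\begin{theorem}\label{ThmIntro}
Let $j_0\in\Q$ and put $c(j_0)=1/(2000(h(j_0)+11))$. Every elliptic curve $E$ over $\Q$ with $j$-invariant $j_0$ satisfies
$$
1+\rk E(\Q)\ge c(j_0)\cdot\log\max\{\beta_x(E),\beta_y(E)\}.
$$
\end{theorem}

\begin{theorem}\label{ThmTorIntro}
Let $E$ be an elliptic curve over $\Qa$ in Weierstrass form, with $j$-invariant $j_0$. If the $x$-coordinates or the $y$-coordinates of $N$ torsion points form a non-trivial arithmetic progression, then $\log N\le 2000(h(j_0)+11)$.
\end{theorem}

Both come from the main result of that paper, \cite[Theorem 6.1]{GFP}, which allows any rational function $g$ of degree $d\ge2$ in place of the coordinates, and any subgroup of $E(\Qa)$ of finite rank $r$. Our purpose is to give an elementary proof of this general result (cf.\ Theorem \ref{ThmMain}).

Let us recall the existing proofs. In \cite{GFP}, progressions are encoded as points of a surface in a power of $E$. Nevanlinna theory locates the translates of abelian subvarieties in this surface, and R\'emond's quantitative Mordell--Lang theorem \cite{Remond} counts the remaining points. The shortest proof we know of is in \cite{GFPpatterns}: one shows that the components of the curve $g(P)-g(Q)=\mathrm{const}$ in $E^2$ have genus at least $2$, and applies the uniform Mordell--Lang theorem of Gao, Ge and K\"uhne \cite{GGK}. This also removes the dependence on $j_0$, as explained in \cite{GFPnote}. Harrison, Mudgal and Schmidt \cite{HMS} obtain an effective uniform bound from the Mordell--Lang estimates of David and Philippon \cite{DP}, and Choi \cite{Choi2} gives another proof based on \cite{GGK}. The later works treat many patterns that we do not consider, but each of these proofs rests on a quantitative form of Faltings' theorem.

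The closest work in spirit is an earlier paper of Choi \cite{Choi1}, which avoids Faltings' theorem by combining gap principles, an analysis of denominators and bounds for spherical codes. That argument is specific to $x$-coordinates of points defined over $\Q$. See also \cite{BST} for an approach by heights in rank one.

Our proof runs as follows. Normalize the progression so that $g(P_i)=i$ for $1\le i\le N$, and let $R$ be the largest canonical height of a difference of two of the $P_i$. For any $T\ge1$, a proportion at least $(4T+1)^{-r}$ of the points lie in a cluster where differences have height at most $R/T^2$. The cluster contains a point $P_n$, several points with indices near $n$, and one with index far from $n$. The nearby indices determine the algebraic relation between $g(P)-n$ and $x(P-P_n)$ by interpolation. So this relation has height $O_d(B)$, where
$$
B=R/T^2+O_{d,T}(1+r+h(j_0)).
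$$
Evaluating the relation at the distant index gives $\log N=O_d(B)$. Evaluating it at all indices then gives $R=O_d(B)$. For $T$ large in terms of $d$ the term $R/T^2$ can be absorbed, and the theorem follows.

The ingredients are classical. Counting points by packing in the Mordell--Weil space goes back to Mumford \cite{Mumford}. Interpolation through points of small height is a known way of making such counts independent of the height of a variety; see Schmidt \cite{Schmidt} and R\'emond \cite{Remond}. The comparison of heights along an algebraic relation is a crude form of N\'eron's quasi-equivalence, for which see \cite{Habegger}. Our contribution is the observation that, for arithmetic progressions, these tools suffice.

The proof of the main theorem is complete at the end of Section \ref{SecArith}. There is one further point in \cite{GFP}: formula (1.1) there gives an admissible value of $c(j_0)$ that is below $80^{-46}$, but decays only like $1/\log h(j_0)$. To recover this as well, in Section \ref{SecUnif} we add one estimate for local heights and remove $j_0$ altogether.

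\begin{theorem}[cf.\ Sec.\ \ref{SecUnif}]\label{ThmUnifIntro}
Theorem \ref{ThmIntro} also holds with $c(j_0)=10^{-16}$ for every $j_0$.
\end{theorem}


\section{Review of heights}

The material in this section is standard; see \cite[Ch.\ 1]{BG} and \cite[Ch.\ VIII]{AEC}. We give the short proofs in order to have explicit constants.

\subsection{The Weil height}

For a place $v$ of a number field $K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value of $\Q$, and put $w_v=[K_v:\Q_v]/[K:\Q]$. Let $\chi_v=1$ if $v$ is archimedean and $\chi_v=0$ otherwise, so that $\sum_v w_v\chi_v=1$. The height of a non-zero vector $\mathbf{c}$ over $K$ is $h(\mathbf{c})=\sum_v w_v\log\|\mathbf{c}\|_v$, where $\|\cdot\|_v$ is the maximum norm. It is independent of $K$ and, by the product formula, invariant under scaling. The height of a non-zero polynomial is that of its vector of coefficients. For $\alpha\in\Qa$ we put $h(\alpha)=h((1,\alpha))$, and $h(\infty)=0$. Thus $h(n)=\log|n|$ for non-zero integers $n$.

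\begin{lemma}\label{LemmaWeil}
The following hold over $\Qa$.
\begin{itemize}
\item[(i)] Consider a matrix with $s+1$ columns whose rows are non-zero and have height at most $H$. If its kernel is the line spanned by $\mathbf{c}$, then $h(\mathbf{c})\le sH+\log s!$.
\item[(ii)] Let $F(X,Y)$ be a polynomial of degree at most $n$ in $X$. If $F(\alpha,\beta)=0$ and $F(\alpha,Y)$ is not the zero polynomial, then $h(\beta)\le n\,h(\alpha)+h(F)+\log(2n+2)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Choose $s$ independent rows. By Cramer's rule, $\mathbf{c}$ is proportional to the vector of their signed maximal minors. At a place $v$, each minor is bounded by $(s!)^{\chi_v}$ times the product of the norms of these rows. Take logarithms and sum over $v$ with the weights $w_v$.

(ii) Let $c$ be the leading coefficient of $F(\alpha,Y)$. Cauchy's bound for the roots of a polynomial gives
$$
|c|_v\max\{1,|\beta|_v\}\le 2^{\chi_v}\|F(\alpha,Y)\|_v\le(2n+2)^{\chi_v}\|F\|_v\max\{1,|\alpha|_v\}^n .
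$$
Sum as before, and use the product formula for $c$.
\end{proof}

\subsection{The canonical height}\label{SecCanonical}

Let $E$ be an elliptic curve over $\Qa$ with $j$-invariant $j_0$. We fix the model $y^2=x^3+ax+b$ of $E$ with $(a,b)=(0,1)$ if $j_0=0$, with $(a,b)=(1,0)$ if $j_0=1728$, and with $a=b=27j_0/(6912-4j_0)$ otherwise. From now on $x$ is the coordinate on this model. We normalize the canonical height as
$$
\hh(P)=\lim_{n\to\infty}4^{-n}h(x(2^nP)),
$$
which is twice the one in \cite{AEC,ATAEC}. If $\Gamma\subseteq E(\Qa)$ is a finitely generated subgroup of rank $r$, then $\hh$ induces a positive definite quadratic form on $\Gamma\otimes\R\simeq\R^r$ (cf.\ \cite[VIII.9]{AEC}).

\begin{lemma}\label{LemmaDelta}
Put $\delta=5h(j_0)+60$. Then $|\hh(P)-h(x(P))|\le\delta$ for all $P\in E(\Qa)$.
\end{lemma}

\begin{proof}
Duplication acts on $x=X/Z$ by the pair of coprime forms
$$
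\Phi_1=X^4-2aX^2Z^2-8bXZ^3+a^2Z^4,\qquad \Phi_2=4X^3Z+4aXZ^3+4bZ^4 .
$$
Since $h(a)\le h(j_0)+\log6916$, the vector of all their coefficients has height $H\le2h(j_0)+20$. Let $\rho\ne0$ be their resultant. Each of $\rho X^7$ and $\rho Z^7$ can be written as $A_1\Phi_1+A_2\Phi_2$, with cubic forms $A_1,A_2$ whose coefficients are cofactors of the $8\times8$ Sylvester matrix. Estimating at each place, we get
$$
-7H-\log 8!\le h(x(2P))-4h(x(P))\le H+\log5 .
$$
Tate's telescoping sum then gives $|\hh(P)-h(x(P))|\le(7H+\log8!)/3\le\delta$.
\end{proof}


\section{Preliminary lemmas on interpolation and packing}

\subsection{Interpolation}

If two functions have small height at a few points, then their heights are comparable everywhere.

\begin{lemma}\label{LemmaInterp}
Let $f$ and $u$ be rational functions on $E$ over $\Qa$, of degrees $d\ge2$ and $2$ respectively, and let $U\subseteq E(\Qa)$ be the complement of their poles. Let $B\ge1$. Suppose that $h(f(Q))\le B$ and $h(u(Q))\le B$ for $4d+1$ distinct points $Q\in U$. Then for every $P\in U$ we have
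\begin{align}
h(f(P))&\le d\,h(u(P))+16d^2B,\label{Eqnf}\\
h(u(P))&\le 2\,h(f(P))+16d^2B.\label{Eqnu}
\end{align}
\end{lemma}

\begin{proof}
Let $F\in\Qa[X,Y]$ be irreducible with $F(f,u)=0$. Then $\deg_XF=[\Qa(f,u):\Qa(u)]$ is $1$ or $2$, and likewise $1\le\deg_YF\le d$.

Let $G$ be a polynomial with $\deg_XG\le\deg_XF$ and $\deg_YG\le\deg_YF$ such that $G(f(Q),u(Q))=0$ at the $4d+1$ given points. The function $G(f,u)$ has at most $2\cdot d+d\cdot2=4d$ poles counted with multiplicity, so it vanishes identically. Hence $F$ divides $G$, and $G$ is a scalar multiple of $F$.

Thus the coefficient vector of $F$ spans the kernel of the matrix with rows $(f(Q)^iu(Q)^l)_{i,l}$, where $0\le i\le\deg_XF$ and $0\le l\le\deg_YF$. There are at most $3(d+1)\le4d+1$ columns, and each row has height at most $(2+d)B\le2dB$. Lemma \ref{LemmaWeil}(i) gives
$$
h(F)\le8d^2B+4d\log(4d),\qquad\text{and so}\qquad h(F)+\log(2d+2)\le16d^2B .
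$$
As $F$ is irreducible and involves both variables, no specialization $F(\alpha,Y)$ or $F(X,\beta)$ is the zero polynomial. Both inequalities now follow from Lemma \ref{LemmaWeil}(ii).
\end{proof}

\subsection{Packing}

\begin{lemma}\label{LemmaCluster}
Let $p_1,\dots,p_N$ be points of the Euclidean space $\R^r$, not necessarily distinct, and let $R=\max_{i,l}\|p_i-p_l\|^2$. Let $k$ and $T$ be positive integers and put
$$
M=2(k+1)(4T+1)^r .
$$
If $N\ge M$, then there is a set $I\subseteq\{1,\dots,N\}$ such that
\begin{itemize}
\item[(a)] $\|p_i-p_l\|^2\le R/T^2$ for all $i,l\in I$;
\item[(b)] $I$ contains indices $n<n_1<\dots<n_k$ with $n_k-n\le M$;
\item[(c)] $I$ contains an index $m$ with $|m-n|\ge N/M$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\rho=\sqrt R/(2T)$. We claim that the points can be covered by at most $(4T+1)^r$ closed balls of radius $\rho$. This is clear if $R=0$. Otherwise, take as centers a maximal subset of the points with mutual distances greater than $\rho$. The balls of radius $\rho/2$ about these centers are disjoint and lie in the ball of radius $\sqrt R+\rho/2=(4T+1)\rho/2$ about $p_1$. Comparing volumes proves the claim.

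Hence one of the covering balls contains $p_i$ for a set $I$ of at least $N/(4T+1)^r=2(k+1)N/M$ indices, and (a) holds. Listing $I$ in increasing order, we can form $\lfloor2N/M\rfloor\ge N/M$ disjoint blocks of $k+1$ consecutive elements. They span disjoint subintervals of $[1,N]$, one of which has length at most $M$. This gives (b). Finally, some $m\in I$ satisfies $|m-n|\ge(\#I-1)/2\ge N/M$.
\end{proof}


\section{Arithmetic progressions in groups of finite rank}\label{SecArith}

\subsection{The main theorem}

As usual, $\rk\Gamma=\dim_\Q(\Gamma\otimes\Q)$ for an abelian group $\Gamma$. The following is \cite[Theorem 6.1]{GFP} with an explicit constant.

\begin{theorem}\label{ThmMain}
Let $E$ be an elliptic curve over $\Qa$ with $j$-invariant $j_0$, let $g\in\Qa(E)$ have degree $d\ge2$, and let $\Gamma\subseteq E(\Qa)$ be a subgroup of finite rank $r$. Let $P_1,\dots,P_N\in\Gamma$ be points, none of them a pole of $g$, whose values $g(P_1),\dots,g(P_N)$ form a non-trivial arithmetic progression. Then
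\begin{equation}\label{EqnMain}
\log N\le34d^2\big((1+r)\log(101d)+5h(j_0)+60\big).
\end{equation}
In particular $1+r>\kappa(j_0,d)\cdot\log N$, where $\kappa(j_0,d)^{-1}=35d^2(\log(101d)+5h(j_0)+60)$.
\end{theorem}

\subsection{Proof of Theorem \ref{ThmMain}}\label{SecProof}

Composing $g$ with an invertible affine map does not change its degree, so we may assume that
$$
g(P_i)=i\qquad(1\le i\le N).
$$
In particular the $P_i$ are distinct. We may also assume that they generate $\Gamma$, since this can only lower $r$. Then $\Gamma\otimes\R$ is a Euclidean space of dimension $r$ with squared norm $\hh$. Let $\delta$ be as in Lemma \ref{LemmaDelta}, and put
$$
R=\max_{i,l}\hh(P_i-P_l).
$$

\begin{lemma}\label{LemmaKey}
Let $k\ge4d+1$ and $T\ge1$ be integers, and put
$$
M=2(k+1)(4T+1)^r,\qquad B=R/T^2+\log M+\delta .
$$
If $N\ge M$, then $\log N\le17d^2B$ and $R\le204d^2B$.
\end{lemma}

\begin{proof}
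Apply Lemma \ref{LemmaCluster} to the images of the $P_i$ in $\Gamma\otimes\R$, obtaining $I$ and $n,n_1,\dots,n_k,m\in I$. Consider the functions
$$
f(P)=g(P)-n,\qquad u(P)=x(P-P_n).
$$
They have degrees $d$ and $2$, and no $P_i$ with $i\ne n$ is a pole of either. For every $i\ne n$ we have
$$
h(f(P_i))=\log|i-n|,\qquad |h(u(P_i))-\hh(P_i-P_n)|\le\delta .
$$
By (a), $h(u(P_i))\le B$ for all $i\in I$ with $i\ne n$. By (b), $h(f(P_i))\le\log M\le B$ for $i=n_1,\dots,n_k$. So Lemma \ref{LemmaInterp} applies.

By (c) and \eqref{Eqnf} at the point $P_m$,
$$
\log N\le\log M+h(f(P_m))\le B+dB+16d^2B\le17d^2B .
$$
Using this and \eqref{Eqnu}, for every $i\ne n$ in $\{1,\dots,N\}$ we get
$$
\hh(P_i-P_n)\le\delta+2\log N+16d^2B\le51d^2B .
$$
The triangle inequality gives $R\le4\cdot51d^2B$.
\end{proof}

Now take $k=4d+1$ and $T=25d$, so that $M\le(101d)^{1+r}$. If $N<M$, then \eqref{EqnMain} is clear. Otherwise, Lemma \ref{LemmaKey} gives $R/T^2\le204B/625\le B/2$. By the definition of $B$ this forces $B\le2(\log M+\delta)$, and hence
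$$
\log N\le17d^2B\le34d^2(\log M+\delta).
$$
This proves Theorem \ref{ThmMain}. \qed

\subsection{Consequences}\label{SecConsequences}

\begin{proof}[Proof of Theorems \ref{ThmIntro} and \ref{ThmTorIntro}]
The two coordinates of any Weierstrass equation are functions of degrees $2$ and $3$. For $d\le3$, inequality \eqref{EqnMain} gives
$$
\log N\le2000(r+h(j_0)+11)\le2000(h(j_0)+11)(1+r).
$$
For Theorem \ref{ThmIntro} take $\Gamma=E(\Q)$. For Theorem \ref{ThmTorIntro} take the torsion subgroup of $E(\Qa)$, which has rank $0$.
\end{proof}


\section{Removing the dependence on the $j$-invariant}\label{SecUnif}

\subsection{A uniform bound}

This section is not needed for Theorem \ref{ThmMain}. Its aim is the following refinement.

\begin{theorem}\label{ThmUnif}
Under the assumptions of Theorem \ref{ThmMain} we have $\log N\le10^{11}d^{10}(1+r)$.
\end{theorem}

The point is that the cluster used above also controls $h(j_0)$, so that $\delta$ can be absorbed together with $R/T^2$.

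\begin{lemma}\label{Lemmaj}
Let $f\in\Qa(E)$ have degree $d\ge2$, let $k=2000d^3$, and let $M\ge k$. Let $Q_1,\dots,Q_k\in E(\Qa)$ be such that the values $m_i=f(Q_i)$ are distinct integers in $[1,M]$, and put $A=\max_{i,l}\hh(Q_i-Q_l)$. Then
$$
h(j_0)\le6kA+21dk^2\log M .
$$
\end{lemma}

We prove this by averaging local heights over the differences $Q_i-Q_l$, a method of Hindry and Silverman \cite{HS}; see also \cite{Petsche}. DeMarco, Krieger and Ye \cite{DKY} use the places where $E$ degenerates in a similar way, to bound a height pairing from below.

\subsection{Local heights}

Let $K$ be a number field over which $E$, $f$, the $Q_i$, and the zeros and poles of $f$ are defined, and such that $E$ has good or split multiplicative reduction at every finite place. Let $S$ consist of the archimedean places and the places of multiplicative reduction. N\'eron's local heights $\lambda_v$ satisfy $\hh=2\sum_vw_v\lambda_v$ on the non-zero points of $E(K)$, and $\lambda_v\ge0$ for $v\notin S$ (cf.\ \cite[VI.2.1, VI.4.1]{ATAEC}). Hence
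\begin{equation}\label{EqnGlobal}
\sum_{v\in S}w_v\sum_{i\ne l}\lambda_v(Q_i-Q_l)\le k^2A/2 .
\end{equation}

Let $v\in S$. Put $L=K_v$ if $v$ is finite and $L=\C$ otherwise. There is an analytic uniformization $E(L)\simeq L^\times/q^\Z$ with $\ell_v=-\log|q|_v>0$ (cf.\ \cite[Ch.\ V]{ATAEC}). If $v$ is finite, then $\ell_v=\log|j_0|_v$. If $v$ is archimedean, we take $q=e^{2\pi i\tau}$ with $\tau$ in the standard fundamental domain. Then $|q|_v<1/200$, and $|j_0|_v\le|q|_v^{-1}+2079$ by \cite[Lemma 1]{BMZ}. Since $|j_0|_v\le1$ outside $S$, we obtain
\begin{equation}\label{Eqnhj}
h(j_0)\le3+\sum_{v\in S}w_v\ell_v .
\end{equation}

For $z\in L^\times$ put
$$
\alpha(z)=\frac{\log|z|_v}{\log|q|_v},\qquad\theta(z)=\prod_{n\ge0}(1-q^nz)(1-q^{n+1}/z).
$$
The map $\alpha$ induces a homomorphism $\alpha:E(L)\to\R/\Z$. Let $\mathbf{B}_2$ be the function on $\R/\Z$ given by $t^2-t+1/6$ for $0\le t\le1$. If a non-zero point $P$ is represented by $z$ with $0\le\alpha(z)<1$, then by \cite[VI.3.4, VI.4.2]{ATAEC}
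\begin{equation}\label{EqnLambda}
\lambda_v(P)=\tfrac12\mathbf{B}_2(\alpha(P))\,\ell_v-\log|\theta(z)|_v\ge\tfrac12\mathbf{B}_2(\alpha(P))\,\ell_v-2\chi_v .
\end{equation}
The inequality holds because $|\theta(z)|_v\le1$ for finite $v$, while $|\theta(z)|_v\le\prod_{n\ge0}(1+200^{-n})^2<e^2$ for archimedean $v$.

Finally, let $a_1,\dots,a_d$ and $b_1,\dots,b_d$ be any representatives in $L^\times$ of the zeros and poles of $f$, listed with multiplicity. By Abel's theorem $\prod_\nu b_\nu/a_\nu=q^s$ for some $s\in\Z$, and there is a constant $c$ with
\begin{equation}\label{EqnTheta}
f(z)=c\,z^s\prod_{\nu=1}^d\frac{\theta(z/a_\nu)}{\theta(z/b_\nu)} .
\end{equation}
Indeed, $\theta(qz)=-\theta(z)/z$, so both sides are $q$-periodic meromorphic functions with the same divisor. See \cite{Roquette} for the non-archimedean case.

\subsection{An empty arc}

Keep the assumptions of Lemma \ref{Lemmaj}. Put $\eta=1/(10d)$ and $D=\prod_im_i\prod_{i<l}|m_i-m_l|$. Let $\mu_v=-\log|D|_v$ for finite $v$, and $\mu_v=2\log M$ for archimedean $v$. These numbers are non-negative, and
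\begin{equation}\label{EqnMu}
\sum_{v\in S}w_v\mu_v\le\log D+2\log M\le k^2\log M .
\end{equation}

\begin{lemma}\label{LemmaArc}
If $v\in S$ and $\eta\ell_v>\mu_v$, then some arc of length $\eta$ in $\R/\Z$ contains none of the points $\alpha(Q_i)$.
\end{lemma}

\begin{proof}
As $f$ has at most $2d$ zeros and poles, their images under $\alpha$ miss some open arc $(t,t+5\eta)$. Choose the $a_\nu$ and $b_\nu$ with $\alpha(a_\nu),\alpha(b_\nu)\in[t+5\eta-1,t]$. If the lemma fails, there are points $Q_i\ne Q_l$ with representatives $z,z'$ such that
$$
\alpha(z)\in[t+\eta,t+2\eta],\qquad\alpha(z')\in[t+3\eta,t+4\eta].
$$
Put $\varepsilon=|q|_v^\eta<e^{-\mu_v}$, so that $|z'/z|_v\le\varepsilon$. By \eqref{EqnTheta},
$$
m_l/m_i=(z'/z)^s\,\omega ,
$$
where $\omega$ is a product of $4d$ factors $\theta(\zeta)^{\pm1}$ with $\eta\le\alpha(\zeta)\le1-\eta$. The last condition says that $|\zeta|_v\le\varepsilon$ and $|q/\zeta|_v\le\varepsilon$. Let $\sigma$ be the non-zero rational number $m_l/m_i$, $m_i/m_l$ or $(m_l-m_i)/m_i$, according as $s>0$, $s<0$ or $s=0$.

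If $v$ is finite, the product defining $\theta$ shows that $|\omega-1|_v\le\varepsilon<1$. In all three cases we get $|\sigma|_v\le\varepsilon<|D|_v$. This is impossible, since the numerator of $\sigma$ divides $D$.

If $v$ is archimedean, then $\varepsilon<M^{-2}$. From $|\log(1-w)|\le2|w|$ for $|w|\le1/2$ we get $|\log\theta(\zeta)|\le4\varepsilon/(1-|q|)\le5\varepsilon$, and hence $|\omega-1|\le40d\varepsilon\le1/2$. In all three cases $|\sigma|\le40d\varepsilon<1/M$. This is impossible, since the denominator of $\sigma$ is at most $M$.
\end{proof}

\subsection{Proof of Lemma \ref{Lemmaj}}

For $v\in S$ put $\psi(t)=\sum_{i=1}^k(\{t-\alpha(Q_i)\}-\frac12)$, where $\{\cdot\}$ is the fractional part. The identity $\int_0^1(\{t\}-\frac12)(\{t-t'\}-\frac12)\,dt=\frac12\mathbf{B}_2(t')$ gives
$$
J_v:=\frac12\sum_{i,l}\mathbf{B}_2(\alpha(Q_i-Q_l))=\int_0^1\psi(t)^2\,dt\ge0 .
$$
If $\eta\ell_v>\mu_v$, then by Lemma \ref{LemmaArc} the function $\psi$ is linear of slope $k$ on an arc of length $\eta$, and so $J_v\ge k^2\eta^3/12=k/6$. Otherwise $\ell_v-10d\mu_v\le0$. In both cases $J_v\ell_v\ge\frac k6(\ell_v-10d\mu_v)$. The terms with $i=l$ contribute $k/12$ to $J_v$, so \eqref{EqnLambda} gives
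$$
\sum_{i\ne l}\lambda_v(Q_i-Q_l)\ge\Big(J_v-\frac k{12}\Big)\ell_v-2k^2\chi_v\ge\frac k{12}\big(\ell_v-20d\mu_v-24k\chi_v\big).
$$
Sum over $v\in S$ with the weights $w_v$. By \eqref{EqnGlobal}, \eqref{Eqnhj} and \eqref{EqnMu} we obtain
$$
6kA\ge h(j_0)-3-20dk^2\log M-24k ,
$$
and the lemma follows because $24k+3\le dk^2\log M$. \qed

\subsection{Proof of Theorem \ref{ThmUnif}}

We return to the notation of Section \ref{SecProof}, now with $k=2000d^3$ and $T=2k$. Then $\log M\le(1+r)\log(8k+1)\le6d(1+r)$, so we may assume that $N\ge M$. By Lemma \ref{LemmaCluster}, we can apply Lemma \ref{Lemmaj} to $f=g-n$ and the points $Q_i=P_{n_i}$, for which $A\le R/T^2$. This gives
$$
B=R/T^2+\log M+5h(j_0)+60\le31kR/T^2+106dk^2\log M .
$$
By Lemma \ref{LemmaKey} we have $31kR/T^2\le1581d^2B/k\le B/2$. Therefore $B\le212dk^2\log M$, and
$$
\log N\le17d^2B\le17\cdot212\cdot2000^2\cdot6\cdot d^{10}(1+r)\le10^{11}d^{10}(1+r).
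$$
This proves Theorem \ref{ThmUnif}. Since $10^{11}\cdot3^{10}<10^{16}$, Theorem \ref{ThmUnifIntro} follows as in Section \ref{SecConsequences}. \qed


\begin{thebibliography}{99}

\bibitem{BMZ} Yu. Bilu, D. Masser, U. Zannier, \emph{An effective ``theorem of Andr\'e'' for CM-points on a plane curve}. Math. Proc. Cambridge Philos. Soc. 154 (2013), 145--152.

\bibitem{BG} E. Bombieri, W. Gubler, \emph{Heights in Diophantine geometry}. Cambridge University Press, 2006.

\bibitem{Bremner} A. Bremner, \emph{On arithmetic progressions on elliptic curves}. Experiment. Math. 8 (1999), 409--413.

\bibitem{BST} A. Bremner, J. Silverman, N. Tzanakis, \emph{Integral points in arithmetic progression on $y^2=x(x^2-n^2)$}. J. Number Theory 80 (2000), 187--208.

\bibitem{Choi1} S. Choi, \emph{Additive rigidity for $x$-coordinates of rational points on elliptic curves}. Preprint (2025), arXiv:2510.03828.

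\bibitem{Choi2} S. Choi, \emph{Additive rigidity for images of rational points on abelian varieties I: the simple case}. Preprint (2026), arXiv:2603.24340.

\bibitem{DP} S. David, P. Philippon, \emph{Minorations des hauteurs normalis\'ees des sous-vari\'et\'es des puissances des courbes elliptiques}. Int. Math. Res. Pap. IMRP 2007.

\bibitem{DKY} L. DeMarco, H. Krieger, H. Ye, \emph{Uniform Manin--Mumford for a family of genus $2$ curves}. Ann. of Math. (2) 191 (2020), 949--1001.

\bibitem{GGK} Z. Gao, T. Ge, L. K\"uhne, \emph{The uniform Mordell--Lang conjecture}. arXiv:2105.15085.

\bibitem{GFP} N. Garcia-Fritz, H. Pasten, \emph{Elliptic curves with long arithmetic progressions have large rank}. Int. Math. Res. Not. IMRN 2021, no. 10, 7394--7432.

\bibitem{GFPnote} N. Garcia-Fritz, H. Pasten, \emph{A note on Bremner's conjecture and uniformity}. Preprint (2026), arXiv:2604.04850.

\bibitem{GFPpatterns} N. Garcia-Fritz, H. Pasten, \emph{Patterns on elliptic curves beyond Bremner's conjecture}. Preprint (2026), arXiv:2605.14962.

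\bibitem{Habegger} P. Habegger, \emph{Quasi-equivalence of heights and Runge's theorem}. arXiv:1608.04206.

\bibitem{HMS} J. Harrison, A. Mudgal, H. Schmidt, \emph{Uniform sum-product phenomenon for algebraic groups and Bremner's conjecture}. Preprint (2026), arXiv:2603.06483.

\bibitem{HS} M. Hindry, J. Silverman, \emph{Sur le nombre de points de torsion rationnels sur une courbe elliptique}. C. R. Acad. Sci. Paris S\'er. I Math. 329 (1999), 97--100.

\bibitem{Mumford} D. Mumford, \emph{A remark on Mordell's conjecture}. Amer. J. Math. 87 (1965), 1007--1016.

\bibitem{Petsche} C. Petsche, \emph{Small rational points on elliptic curves over number fields}. New York J. Math. 12 (2006), 257--268.

\bibitem{Remond} G. R\'emond, \emph{D\'ecompte dans une conjecture de Lang}. Invent. Math. 142 (2000), 513--545.

\bibitem{Roquette} P. Roquette, \emph{Analytic theory of elliptic functions over local fields}. Vandenhoeck \& Ruprecht, G\"ottingen, 1970.

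\bibitem{Schmidt} W. M. Schmidt, \emph{Heights of points on subvarieties of $\mathbb{G}_m^n$}. In: Number theory (Paris, 1993--1994), London Math. Soc. Lecture Note Ser. 235, 1996, 157--187.

\bibitem{AEC} J. Silverman, \emph{The arithmetic of elliptic curves}. Second edition. Graduate Texts in Mathematics 106, Springer, 2009.

\bibitem{ATAEC} J. Silverman, \emph{Advanced topics in the arithmetic of elliptic curves}. Graduate Texts in Mathematics 151, Springer, 1994.

\end{thebibliography}

\end{document}
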